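\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfy}{\mathbf y}
\newcommand{\bfe}{\mathbf e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
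\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\OS}{\mathcal O_S^*}
\newcommand{\sh}{\mathsf h}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Lacunary products of matrices]{Transcendental products of matrices along lacunary sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic independence, lacunary sequences, Mahler's method, Subspace Theorem}
\subjclass[2020]{Primary: 11J85, 11J87. Secondary: 11B39.}

\begin{abstract}
Let $Y=A(\bfx_1)A(\bfx_2)\cdots$ be a product of invertible matrices, where $A$ is a matrix of rational functions, $\bfx_k$ is an $S$-unit point of height $O(n_k)$, and $A(\bfx_k)$ tends to the identity exponentially in $n_k$. Assuming only that $(n_k)$ is lacunary, we prove that the Zariski closure of $Y$ over $\Qbar$ is a coset of an algebraic group, namely the smallest group modulo which the product telescopes. It follows that products at multiplicatively independent points are algebraically independent of each other, and that $\prod A(\alpha^{n_k})$ has the largest possible transcendence degree unless the $n_k$ satisfy bounded linear recurrences. Mahler's method gives results of this kind when there is a functional equation; our proofs use the Subspace Theorem and need none. We also give applications to continued fractions and to the Fibonacci series of Erd\H{o}s and Graham.
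\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $F_n$ for the $n$th Fibonacci number. Millin's identity
$$\sum_{k\geq 0}\frac1{F_{2^k}}=\frac{7-\sqrt5}{2}$$
led Erd\H{o}s and Graham \cite[pp.~64--65]{EG} to the following question (see \cite[\S1.3]{Bad} for its history).

\begin{question}\label{q:EG}
Suppose that $n_{k+1}/n_k\geq c>1$ for all $k$. Must $\sum 1/F_{n_k}$ be irrational?
\end{question}

K.~D.~Nguyen \cite{Ng} proved that the sum is transcendental when $c>2$. Millin's series is algebraic for a visible reason: it telescopes. Behind Question~\ref{q:EG} there is thus a wider problem. Is telescoping the \emph{only} source of algebraic relations among numbers built from a lacunary sequence? Series and infinite products are special cases of infinite products of matrices, and we answer this question affirmatively in that generality (Theorem~\ref{thm:main}). Here is a consequence that needs no definitions.

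\begin{theorem}\label{thm:generic}
Let $A\in\GL_m(\Qbar(z))$ satisfy $A(0)=I$, and let $G$ be the smallest algebraic subgroup of $\GL_m$ containing all invertible values of $A$. Let $\alpha$ be algebraic with $0<|\alpha|<1$. Let $n_1,n_2,\ldots$ be positive integers with $n_{k+1}/n_k\geq c>1$ such that each $A(\alpha^{n_k})$ is defined and invertible. Then at least one of the following holds.
\begin{itemize}
\item[(i)] The entries of $A(\alpha^{n_1})A(\alpha^{n_2})\cdots$ generate a field of transcendence degree $\dim G$.
\item[(ii)] There is an integer $B$ such that for every $k>B$ we have a relation $\sum_{|i|\leq B}e_in_{k+i}=e$, with integers $e_i,e$ of absolute value at most $B$ and $e_0\neq0$.
\end{itemize}
\end{theorem}

For instance, when $n_k=\lfloor\pi^k\rfloor$, every algebraic relation among the entries of
$$\prod_{k\geq1}\begin{pmatrix}1&\alpha^{n_k}\\ \alpha^{n_k}&1+\alpha^{2n_k}\end{pmatrix}$$
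follows from the fact that the determinant is $1$.

\medskip

Earlier work relies mainly on two methods. The first is Mahler's method. It applies when the points form an orbit of a monomial map, as they do for $n_k=d^k$; see \cite{BT} for Fibonacci series. In that setting the theory is essentially complete. Nishioka \cite{Ni} computed the transcendence degree of the values of a linear Mahler system. Philippon \cite{Ph} and Adamczewski--Faverjon \cite{AF1} showed that relations among the values come from relations among the functions, and \cite{AF2} treats several variables and independent points. Loxton and van der Poorten \cite{LvdP} obtained transcendence results for certain chains of equations. An arbitrary lacunary sequence provides no such equations.

The second method is the Subspace Theorem. It needs no equation, but it has mostly yielded the transcendence of one number at a time. Examples are the theorem of Corvaja--Zannier \cite{CZ1} on lacunary power series, the theorem of Adamczewski--Bugeaud \cite{AB} on expansions of low complexity, the recent extensions in \cite{LOW,QKN}, and \cite{Ng}. We are not aware of an earlier description of the algebraic relations for noncommutative products along arbitrary lacunary sequences.

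\medskip

\emph{Throughout the paper}, $K\subset\C$ is a number field, $S$ is a finite set of places of $K$ containing the archimedean ones, $\OS$ is the group of $S$-units, and $h$ is the absolute logarithmic height. Let $A$ be an $m\times m$ matrix over $K(z_1,\ldots,z_r)$. Let $\bfx_1,\bfx_2,\ldots\in K^r$ be points at which a common denominator of its entries does not vanish, and put $A_k=A(\bfx_k)$.

\begin{definition}\label{def:lacunary}
The product $A_1A_2\cdots$ is \emph{lacunary} if there are real numbers $1\leq n_1\leq n_2\leq\cdots$ and $\gamma>0$, an integer $\tau\geq1$, and a matrix $E=E^2$ over $K$ such that:
\begin{itemize}
\item[(L1)] $n_{k+\tau}\geq2n_k$ for every $k$;
\item[(L2)] the nonzero coordinates $x$ of $\bfx_k$ satisfy $h(x)=O(n_k)$ and $\sum_{w\notin S}\big|\log|x|_w\big|=o(n_k)$;
\item[(L3)] $A_k=E+O(e^{-\gamma n_k})$.
\end{itemize}
It is \emph{of unit type} if moreover $E=I$, every $A_k$ is invertible, and the nonzero coordinates of every $\bfx_k$ are $S$-units.
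\end{definition}

Such a product converges. We put $Y_k=A_kA_{k+1}\cdots$ and $Y=Y_1$, and write $K(Y)$ for the field generated by the entries of $Y$.

Call a sequence $b_k\in\bP^d(K)$ \emph{local} if there are an integer $B$ and finitely many tuples $R$ of polynomials over $K$ such that each $b_k$ has homogeneous coordinates $R(\bfx_k,\ldots,\bfx_{k+B})$ for one of these tuples. Let $H$ be an algebraic $K$-subgroup of $\GL_m$. By Chevalley's theorem, $\GL_m/H$ is the orbit of a point $[\bfe]\in\bP^d(K)$ under a representation $\rho$ defined over $K$. We say that the product \emph{telescopes modulo $H$} if there is a local sequence $b_k\in(\GL_m/H)(K)$ with
$$b_k=A_kb_{k+1}\quad\text{for all $k$},\qquad b_k\to[\bfe].$$
Our main result, valid for any choice of $\rho$ and $\bfe$, is the following.

\begin{theorem}\label{thm:main}
Let $Y$ be a lacunary product of unit type. There is a connected algebraic $K$-subgroup $H$ of $\GL_m$ such that the Zariski closure of $Y$ in $\GL_m$ over $\Qbar$ is the coset $YH$, and this coset is defined over $K$. In particular,
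$$\trdeg_K K(Y)=\dim H.$$
The product telescopes modulo an algebraic $K$-subgroup $H'$ if and only if $H'\supseteq H$.
\end{theorem}

For general lacunary products we prove:

\begin{theorem}\label{thm:regular}
Let $Y$ be a lacunary product.
\begin{itemize}
\item[(i)] The fields $K(Y)$ and $\Qbar$ are linearly disjoint over $K$. In particular, each element of $K(Y)$ is transcendental or lies in $K$.
\item[(ii)] Suppose that every $A_k$ is invertible. Let $\bfe\in K^m$ with $E\bfe\neq0$. If the point $[Y\bfe]\in\bP^{m-1}(\C)$ is algebraic, then the sequence $[Y_k\bfe]$ is local.
\end{itemize}
\end{theorem}

\begin{example}\label{ex:merge}
Finitely many products of unit type, along different sequences, combine into one block diagonal product of unit type. Merge the sequences $(n_k)$, replace each matrix $A$ by $I+t(A-I)$ with a new variable $t\in\{0,1\}$, and freeze the variables of the blocks with $t=0$. Taking blocks in $\mathbb G_a$ and $\mathbb G_m$, we see that all algebraic relations among series and scalar products of unit type follow from affine linear relations among the series and multiplicative relations among the products.
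\end{example}

\begin{example}
Condition (L2) allows coefficients of height $o(n_k)$, as in \cite{Ng}. Theorem~\ref{thm:main} fails for such coefficients. If $s_k$ are the partial sums of $\xi=\sum2^{-k!}$, then $\xi^2=\sum(2s_{k-1}2^{-k!}+4^{-k!})$, and the closure of $(\xi,\xi^2)$ in $\mathbb G_a^2$ is a parabola.
\end{example}

The next result is a counterpart, without functional equations, of the purity theorem for independent points in \cite{AF2}.

\begin{corollary}\label{cor:purity}
Let $\Lambda_1,\ldots,\Lambda_s$ be subgroups of $\OS$, each having finite intersection with the product of the others. For each $i$, let $Y^{(i)}$ be a lacunary product of unit type whose points have coordinates in $\Lambda_i\cup\{0\}$. Then
$$\trdeg_K K(Y^{(1)},\ldots,Y^{(s)})=\sum_i\trdeg_K K(Y^{(i)}).$$
\end{corollary}

In concrete cases one can decide exactly when an algebraic value occurs.

\begin{corollary}\label{cor:examples}
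Let $n_1,n_2,\ldots$ be positive integers with $n_{k+1}/n_k\geq c>1$.
\begin{itemize}
\item[(a)] For every algebraic $\alpha$ with $0<|\alpha|<1$, the continued fraction
$$1+\cfrac{\alpha^{n_1}}{1+\cfrac{\alpha^{n_2}}{1+\cdots}}$$
converges to a transcendental number.
\item[(b)] The sum $\sum1/F_{n_k}$ is irrational. It is algebraic if and only if $2n_k$ is a term of the sequence for all large $k$.
\end{itemize}
\end{corollary}

Part (b) answers Question~\ref{q:EG}. Its irrationality assertion has an elementary proof, and we claim no priority for that assertion. Our method is ineffective, and it says nothing about denser series such as $\sum1/F_n$.

\medskip

There are two difficulties. Cut the product where $n_k$ passes $N$, so that $Y=P\Phi$. The tail $\Phi$ can be expanded in $S$-units, while the head $P$ has height $O(N)$ and uncontrolled denominators. As explained in \cite{Ng}, the Subspace Theorem charges for these denominators once per variable; the hypothesis $c>2$ enters there in limiting this loss. We instead \emph{increase} the number of variables, multiplying a relation by so many monomials that a fixed proportion of the linear forms become small. This device is due to Corvaja and Zannier \cite{CZ2}, whose work \cite{CZ3} on $S$-unit points of analytic hypersurfaces is the closest precedent for Proposition~\ref{prop:disjoint}.

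The second difficulty is the lack of self-similarity. A product may telescope over long stretches without telescoping, so a relation seen in the tail for some values of $N$ need not be a true one. We therefore count the relations satisfied by the \emph{head}, with sums of $S$-units as coefficients, and prove that their number is always the same (Proposition~\ref{prop:count}). The relations for consecutive $N$ must then match, and this produces the group. The count uses a height bound modelled on the gcd estimates of \cite{BCZ,Le}. We organize subsequences by ultrafilters, in the spirit of Robinson and Roquette \cite{RR}.

\section{The Subspace Theorem}

We normalize the absolute values $|\cdot|_w$ of $K$ as in \cite[Chapter~1]{BG}. The product formula holds, and a point $\bfy=(y_1:\cdots:y_M)$ has height $h(\bfy)=\sum_w\log|\bfy|_w$, where $|\bfy|_w=\max_i|y_i|_w$. Liouville's inequality states that $\big|\log|y|_w\big|\leq h(y)$ for $y\in K^*$. Let $w_0$ be the place given by $K\subset\C$, so that $|y|_{w_0}=|y|^\kappa$ for a constant $\kappa>0$. We use the following form of the theorem of Schmidt and Schlickewei \cite[Theorem~7.2.2]{BG}.

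\begin{theorem}[Subspace Theorem]\label{thm:ST}
For each $w\in S$, let $L_{w,1},\ldots,L_{w,M}$ be linearly independent linear forms in $M$ variables over $K$. For every $\epsilon>0$, the nonzero $\bfy\in K^M$ with
$$\prod_{w\in S}\prod_{i=1}^M\frac{|L_{w,i}(\bfy)|_w}{|\bfy|_w}<e^{-(M+\epsilon)h(\bfy)}$$
lie in finitely many proper subspaces of $K^M$.
\end{theorem}

We also need a consequence due to Evertse and to van der Poorten and Schlickewei \cite[\S7.4]{BG}.

\begin{theorem}[Unit equation]\label{thm:unit}
Let $c_1,\ldots,c_M\in K^*$. Up to scaling, the equation $\sum c_iu_i=0$ has finitely many solutions in $S$-units with no vanishing proper subsum.
\end{theorem}

\section{Preliminary results and preparation for the proofs}\label{sec:prelim}

A \emph{scale} consists of a nonprincipal ultrafilter on $\N$ and a sequence $N=(N_\iota)$ of positive reals tending to infinity along it. Limits in $\iota$ and the words ``almost all'' refer to this ultrafilter. We identify sequences that agree for almost all $\iota$, and we usually omit $\iota$. A sequence taking finitely many values is thus constant.

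Fix a scale. For a sequence $y$ of complex numbers put $v(y)=-\lim N^{-1}\log|y|$. Then
$$\Omega=\{y:v(y)>-\infty\}\big/\{y:v(y)=+\infty\}$$
is a field containing $\C$, and $v$ is a nonarchimedean valuation on it, trivial on $\C$. The valuation of a vector or matrix is the least valuation of an entry. We write $y\equiv y'$ when $v(y-y')>0$.

For a sequence $y$ in $K$, or in a projective space over $K$, put $\sh(y)=\lim h(y)/N$. The sequences in $K$ with $\sh(y)<\infty$ form a field $\cF$. For $w\in S$ put $\lambda_w(y)=\lim N^{-1}\log|y|_w$. Then $-\lambda_w$ is a valuation on $\cF$, and $\lambda_{w_0}=-\kappa v$. By Liouville's inequality, $|v(y)|\leq\sh(y)/\kappa$ for $y\in\cF^*$. Hence $\cF$ is a subfield of $\Omega$.

If $V\neq0$ is the $K$-span of $y_1,\ldots,y_M\in\cF$, put
$$\den(V)=\lim N^{-1}\sum_{w\notin S}\log\max_i|y_i|_w.$$
This depends only on $V$ and is nondecreasing in $V$. Moreover,
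\begin{equation}\label{eq:height}
\sh(y_1:\cdots:y_M)=\den(V)+\sum_{w\in S}\max_i\lambda_w(y_i).
\end{equation}
Call $u\in\cF^*$ an \emph{almost unit} if $\lim N^{-1}\sum_{w\notin S}\big|\log|u|_w\big|=0$. Almost units form a group and satisfy
\begin{equation}\label{eq:product}
\sum_{w\in S}\lambda_w(u)=0.
\end{equation}
If $u_1,\ldots,u_l$ are almost units, then $\den(u_1V+\cdots+u_lV)=\den(V)$.

\begin{lemma}\label{lem:ST}
Let $V\neq0$ be a finite-dimensional $K$-subspace of $\cF$, and let $\cE_w$ be a basis of $V$ for each $w\in S$. Then
$$\sum_{w\in S}\sum_{y\in\cE_w}\lambda_w(y)+\dim V\cdot\den(V)\geq0.$$
\end{lemma}

\begin{proof}
Fix a basis $\bfy=(y_1,\ldots,y_M)$ and write the elements of $\cE_w$ as $L_{w,i}(\bfy)$. Suppose that the left side is negative. By \eqref{eq:height} and the finiteness of $\sh(\bfy)$, there is $\epsilon>0$ such that $\bfy$ satisfies the inequality of Theorem~\ref{thm:ST} for almost all $\iota$. One proper subspace then contains $\bfy$ for almost all $\iota$. This contradicts the independence of the $y_i$.
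\end{proof}

\begin{lemma}\label{lem:gauss}
Let $u_1,\ldots,u_M$ be almost units, linearly independent over $K$, and let $c_i\in K^*$. Then $\lambda_w(\sum c_iu_i)=\max_i\lambda_w(u_i)$ for every $w\in S$.
\end{lemma}

\begin{proof}
The inequality $\leq$ is clear. For the other, apply Lemma~\ref{lem:ST} with the basis $(u_i)$ at every place, except that at $w$ we replace a $u_i$ maximizing $\lambda_w$ by $\sum c_iu_i$. Then use \eqref{eq:product}.
\end{proof}

Call a family $(y_i)$ in $\Omega^*$ \emph{orthogonal} if $v(\sum c_iy_i)=\min_{c_i\neq0}v(y_i)$ for all $c_i\in K$. Equivalently, its image in the graded $K$-vector space associated with $v$ is linearly independent. Every finite-dimensional $K$-subspace of $\Omega$ has an orthogonal basis.

For a group $\Gamma$ of almost units, let $K[\Gamma]$ and $K(\Gamma)$ be the subring and subfield of $\cF$ that it generates over $K$. The point of the next estimate is that it does not depend on the number of terms in the $\phi_i$.

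\begin{proposition}\label{prop:disjoint}
Let $\cL=K(\Gamma)$ and let $\hL$ be its closure in $\Omega$. If $p_1,\ldots,p_s\in\cF$ are linearly independent over $\cL$, then for all $\phi_1,\ldots,\phi_s\in\hL$ we have
$$v\Big(\sum_i\phi_ip_i\Big)\leq\min_iv(\phi_ip_i)+\frac s\kappa\,\sh(p_1:\cdots:p_s).$$
Hence $\cF$ and $\hL$ are linearly disjoint over $\cL$. In particular, $\cF\cap\hL=\cL$.
\end{proposition}

\begin{proof}
By approximating and clearing denominators, we may assume that $\phi_i\in K[\Gamma]$. We may also assume that $\phi_1\neq0$ and that the minimum is attained at $i=1$. Put $\ell=\sum\phi_ip_i$.

Choose a finite set $\cB\subset\Gamma$ containing $1$ whose span contains every $\phi_i$. Let $W_n$ be the span of the products of $n$ elements of $\cB$, and let $\cE_n$ be a basis of $W_n$ consisting of such products. Since $|\cE_n|$ grows at most polynomially, $\liminf_n|\cE_{n+1}|/|\cE_n|=1$.

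By Lemma~\ref{lem:gauss}, $\cE_{n+1}$ is an orthogonal basis of $W_{n+1}$ and $\phi_1\cE_n$ is an orthogonal family in $W_{n+1}$. The exchange lemma, applied in each graded piece, gives $\cE'\subset\cE_{n+1}$ such that $\phi_1\cE_n\cup\cE'$ is a basis of $W_{n+1}$ with the same multiset of valuations as $\cE_{n+1}$.

Apply Lemma~\ref{lem:ST} to $V=\bigoplus_ip_iW_{n+1}$. For $w\neq w_0$ use the basis $\bigcup_ip_i\cE_{n+1}$. At $w_0$ use
$$\ell\cE_n\ \cup\ p_1\cE'\ \cup\ \bigcup_{i\geq2}p_i\cE_{n+1},$$
which is a basis, as one sees by projecting to the first summand. With \eqref{eq:height} and \eqref{eq:product} we get
$$\kappa|\cE_n|\big(v(\ell)-v(\phi_1p_1)\big)\leq s|\cE_{n+1}|\,\sh(p_1:\cdots:p_s).$$
Divide by $\kappa|\cE_n|$ and take the lower limit in $n$.
\end{proof}

Let $\cG\subset\cF^*$ be the group of elements represented by sequences of $S$-units. The quotient $\cG/\OS$ is torsion-free. By Theorem~\ref{thm:unit}, elements of $\cG$ that are distinct modulo $\OS$ are linearly independent over $K$. So if $\OS\subseteq\Gamma\subseteq\cG$, every finite subset of $K[\Gamma]$ lies in a Laurent polynomial ring $K[t_1^{\pm1},\ldots,t_l^{\pm1}]$ with $t_i\in\Gamma$. The \emph{monomials} of an element of $K[\Gamma]$ are well defined modulo $\OS$.

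\begin{proposition}\label{prop:gcd}
Let $\OS\subseteq\Gamma\subseteq\cG$ and $s\geq1$. Suppose that the linear relations over $K(\Gamma)$ among $p_0,\ldots,p_s\in\cF$ form a line. Then this line is spanned by a vector $(Q_0,\ldots,Q_s)$ over $K[\Gamma]$ whose monomials $u_1,\ldots,u_M$ satisfy
$$\sh(u_1:\cdots:u_M)\leq(s+1)\,\sh(p_0:\cdots:p_s).$$
\end{proposition}

\begin{proof}
Take the $Q_i$ without common factor in a Laurent polynomial ring $R$ as above. Replacing $p_i$ by $p_i-c_ip_0$ for $i\geq1$, with $c_i\in K$, replaces $Q_0$ by $Q_0+\sum c_iQ_i$ and changes neither side of the inequality. We may therefore assume that all of $u_1,\ldots,u_M$ occur in $Q_0$. Then $p_1,\ldots,p_s$ are linearly independent over $K(\Gamma)$.

Let $\cB$ be the set of monomials in the $t_i$ with exponents in $[-n,n]$. Let $\cB^\circ$ be the set of monomials $u$ such that all monomials of $uQ_0$ lie in $\cB$. Then $|\cB^\circ|/|\cB|\to1$ as $n\to\infty$. Writing $\langle\cdot\rangle$ for the $K$-span, put
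$$V_1=\bigoplus_{i\geq1}p_i\langle\cB\rangle,\qquad V=p_0\langle\cB\rangle+V_1.$$
Every relation over $R$ is an $R$-multiple of $(Q_0,\ldots,Q_s)$. Comparing the extreme degrees in each variable, we find that $f\in\langle\cB\rangle$ satisfies $fp_0\in V_1$ exactly when $f\in Q_0\langle\cB^\circ\rangle$.

For $w\in S$, choose a total order on monomials that is compatible with multiplication and refines the order given by $\lambda_w$. Let $q_w$ be the largest monomial of $Q_0$. Then $\cB\setminus q_w\cB^\circ$ is a basis of $\langle\cB\rangle/Q_0\langle\cB^\circ\rangle$, so
$$\cE_w=p_0(\cB\setminus q_w\cB^\circ)\ \cup\ \bigcup_{i\geq1}p_i\cB$$
is a basis of $V$. Lemma~\ref{lem:ST}, \eqref{eq:height} and \eqref{eq:product} give
$$|\cB^\circ|\sum_{w\in S}\lambda_w(q_w)\leq\dim V\cdot\sh(p_0:\cdots:p_s).$$
The sum on the left is $\sh(u_1:\cdots:u_M)$, and $\dim V\leq(s+1)|\cB|$. Let $n\to\infty$.
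\end{proof}

Now consider a lacunary product. Choose an operator norm with $\|E\|\leq1$. Then $\|A_k\cdots A_l-E\|\leq\prod_{i\geq k}(1+\|A_i-E\|)-1$ for $l\geq k$. By (L1) and (L3), the product converges and
\begin{equation}\label{eq:tail}
Y_k=E+O(e^{-\gamma n_k}).
\end{equation}
Define the height of a matrix as that of the projective point formed by $1$ and its entries. We have $h(A_k)=O(n_k)$ and $n_1+\cdots+n_k\leq2\tau n_k$. Hence there is a constant $C$ with
\begin{equation}\label{eq:head}
h(A_1\cdots A_k)\leq Cn_k.
\end{equation}

A \emph{cut} at a scale $N$ is a sequence of indices $j$ with $n_{j-1}\leq N\leq n_j$. Unless stated otherwise, $j$ is the least index with $n_j>N$. Put
$$P=A_1\cdots A_{j-1},\qquad\Phi=Y_j,\qquad\nu_i=\lim n_{j+i}/N\in[0,\infty].$$
If $\nu_i<\infty$, the nonzero coordinates of $\bfx_{j+i}$ are almost units.

\begin{lemma}\label{lem:cut}
Suppose that $\Gamma$ contains the nonzero coordinates of $\bfx_{j+i}$ for all $i\geq0$ with $\nu_i<\infty$, and let $\cL=K(\Gamma)$. Then $Y=P\Phi$, where $P$ is a matrix over $\cF$ with $\sh(P)\leq C$, and $\Phi$ is a matrix over $\hL$ with $\Phi\equiv E$.
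\end{lemma}

\begin{proof}
The claim about $P$ follows from \eqref{eq:head}. By \eqref{eq:tail},
$$v(\Phi-A_j\cdots A_{j+i-1}E)\geq\gamma\nu_i\geq\gamma2^{\lfloor i/\tau\rfloor}\qquad(i\geq0).$$
Take the first $i$ with $\nu_i=\infty$ if there is one, and let $i\to\infty$ otherwise.
\end{proof}

\section{The algebraic elements of $K(Y)$ are in $K$}\label{sec:regular}

\begin{proof}[Proof of Theorem~\ref{thm:regular}(i)]
Take any scale, and $\Gamma$ as in Lemma~\ref{lem:cut}. Let $K'\subset\C$ be a finite extension of $K$ with basis $\beta_1,\ldots,\beta_d$. The $\beta_i$ are linearly independent over $\cF$, and $K'(\Gamma)=\bigoplus\beta_i\cL$. Section~\ref{sec:prelim} applies to $K'$ with the places above $S$.

Given $\phi_1,\ldots,\phi_d\in K[\Gamma]$, express them in terms of elements of $\Gamma$ that are linearly independent over $K$, hence over $K'$. Lemma~\ref{lem:gauss} for $K'$ gives
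\begin{equation}\label{eq:beta}
v\Big(\sum_i\beta_i\phi_i\Big)=\min_iv(\phi_i).
\end{equation}
This identity extends to $\phi_i\in\cL$, and then to $\phi_i\in\hL$.

Suppose that $\sum\beta_iy_i=0$ with $y_i\in K[Y]$. By Lemma~\ref{lem:cut} we can write $y_i=\sum_\mu p_\mu\phi_{i\mu}$, where $\phi_{i\mu}\in\hL$ and the $p_\mu\in\cF$ are linearly independent over $\cL$. The $p_\mu$ remain independent over $K'(\Gamma)$. Proposition~\ref{prop:disjoint} for $K'$ shows that $\sum_i\beta_i\phi_{i\mu}=0$ for each $\mu$. By \eqref{eq:beta}, all $\phi_{i\mu}$ vanish, and so do the $y_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}(ii)]
The vectors $Y_k\bfe$ are nonzero by \eqref{eq:tail} and the invertibility of the $A_k$. By part (i), $[Y\bfe]$ is $K$-rational, and hence so is each $[Y_k\bfe]$. For every cut and every $\Gamma$ as in Lemma~\ref{lem:cut}, the equality $\cF\cap\hL=\cL$ gives
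\begin{equation}\label{eq:rational}
[\Phi\bfe]=P^{-1}[Y\bfe]\in\bP^{m-1}(\cL).
\end{equation}

Enumerate all $m$-tuples of polynomials over $K$ in finitely many variables. If the sequence is not local, then for each $\iota$ there is $j_\iota>\iota$ such that none of the first $\iota$ tuples represents $[Y_{j_\iota}\bfe]$; indeed, finitely many exceptions could be covered by constant tuples. Take the scale $N=n_j$, with any nonprincipal ultrafilter, and the cut $j$. Let $\Gamma$ be generated by the coordinates listed in Lemma~\ref{lem:cut}. Clearing denominators in \eqref{eq:rational} gives a single tuple that represents $[Y_{j_\iota}\bfe]$ for almost all $\iota$. This is a contradiction.
\end{proof}

\begin{remark}
Proposition~\ref{prop:disjoint} also yields Nishioka's theorem \cite{Ni}. Let $f$ be a vector of convergent power series over $K$ with $f(z)=A(z)f(z^d)$, where $d\geq2$. Let $\alpha\in\OS$, $|\alpha|<1$, be such that all $A(\alpha^{d^k})$, $k\geq0$, are defined and invertible. Take $N=d^\iota$, $\xi=\alpha^N$ and $\cL=K(\xi)$. Substituting $\xi$ for $z$ embeds $K(z,f)$ in $\hL$, and $\cF(f(\xi))=\cF(f(\alpha))$. Therefore $\trdeg_KK(f(\alpha))\geq\trdeg_{\cF}\cF(f(\xi))=\trdeg_{K(z)}K(z,f)$.
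\end{remark}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section the product is of unit type. At each scale we take $\cL=K(\cG)$, so that $\Phi\equiv I$ and $P\equiv Y$. Put
$$\cG_v=\{u\in\cG:v(u)=0\},\qquad\cG_h=\{u\in\cG:\sh(u)=0\}\subseteq\cG_v.$$
By Lemma~\ref{lem:gauss}, $v$ is trivial on $K(\cG_v)$, and each $a\in\hL$ with $v(a)\geq0$ is congruent to a unique $\bar a\in K(\cG_v)$. If $a=Q_1/Q_0$ with $Q_i\in K[\cG]$ and $v(a)=0$, then $\bar a$ is obtained by keeping only the terms of least valuation in $Q_0$ and $Q_1$.

Fix $D\geq1$. Let $\cP$ be the space of polynomials over $K$ of degree at most $D$ in the entries of a matrix $X$. A field as a subscript denotes extension of scalars. Write $f^M(X)=f(XM)$, so that $(f^M)^{M'}=f^{M'M}$. We shall compare
$$\cI=\{g\in\cP:g(Y)=0\}\quad\text{and}\quad\cJ=\{f\in\cP_{\cL}:f(P)=0\}.$$
By Proposition~\ref{prop:disjoint},
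\begin{equation}\label{eq:J}
\cJ_{\hL}=\{f\in\cP_{\hL}:f(P)=0\}.
\end{equation}
Let $\bar\cJ$ be the $K(\cG_v)$-space of reductions $\bar f$ of those $f\in\cJ$ with $v(f)\geq0$. Choosing a Pl\"ucker coordinate of $\cJ$ of least valuation gives an echelon basis with integral coefficients. Thus $\dim\bar\cJ=\dim\cJ$, and $\bar\cJ$ is also the reduction of $\cJ_{\hL}$. Since $P\equiv Y$, we have
\begin{equation}\label{eq:small}
v(g(Y))>0\qquad\text{for all }g\in\bar\cJ.
\end{equation}

\begin{lemma}\label{lem:descent}
The space $\bar\cJ$ has a basis with coefficients in $K(\cG_h)$.
\end{lemma}

\begin{proof}
For $0<\epsilon<1$ write $P=P_\epsilon M_\epsilon$, where $P_\epsilon$ is the product of the $A_k$ with $n_k\leq\epsilon N$. Then $\sh(P_\epsilon)\leq C\epsilon$ by \eqref{eq:head}. The matrix $M_\epsilon$ is a product of boundedly many factors, so $M_\epsilon\in\GL_m(\cL)$, and $M_\epsilon\equiv I$ by (L3). The space $\cJ^{M_\epsilon}$ consists of all $f\in\cP_\cL$ vanishing at $P_\epsilon$, and its reduction is again $\bar\cJ$.

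Choose a set $\Theta$ of monomials in $X$ such that $\bar\cJ$ has a basis
$$\theta-\sum_{\mu\notin\Theta}a_{\theta\mu}\,\mu\qquad(\theta\in\Theta).$$
It lifts to a basis of $\cJ^{M_\epsilon}$ of the same shape, with coefficients $a^\epsilon_{\theta\mu}\equiv a_{\theta\mu}$. For fixed $\theta$, the relations over $\cL$ among $\theta(P_\epsilon)$ and the $\mu(P_\epsilon)$, $\mu\notin\Theta$, form a line. By Proposition~\ref{prop:gcd}, $a^\epsilon_{\theta\mu}$ is a quotient of two $K$-linear combinations of distinct monomials $u_1,\ldots,u_M\in\cG$ with
$$\sh(u_1:\cdots:u_M)\leq CD\epsilon\dim\cP.$$
Its reduction $a_{\theta\mu}$ is $0$ or a quotient of two subsums, so $\sh(a_{\theta\mu})$ obeys the same bound. As $\epsilon$ is arbitrary, $\sh(a_{\theta\mu})=0$. Proposition~\ref{prop:gcd} for the pair $(1,a_{\theta\mu})$ now gives $a_{\theta\mu}\in K(\cG_h)$.
\end{proof}

We shall use the following change of scale twice. Suppose that $y_i\in\C$, $u_i\in\cG_h$ and $v(\sum y_iu_i)>0$. Put $N'=\max(\sqrt N,\max_ih(u_i))$, so that $N'/N\to0$. Then
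\begin{equation}\label{eq:lower}
\text{at the scale $N'$, the $u_i$ lie in $\cG$ and $\textstyle\sum y_iu_i=0$ in $\Omega$.}
\end{equation}

\begin{lemma}\label{lem:nonzero}
At every scale the following holds. If $s\geq1$, $u_1,\ldots,u_s\in\cG$ are distinct modulo $\OS$, and $y_1,\ldots,y_s\in K[Y]$ are nonzero, then $\sum y_iu_i\neq0$ in $\Omega$.
\end{lemma}

\begin{proof}
Take a counterexample with $s$ minimal among all scales. Then $s\geq2$, and we may assume $u_1=1$. The sequence $h(u_1:\cdots:u_s)$ is $O(N)$, and it tends to infinity by Northcott's theorem. Replace $N$ by this sequence. The relation persists, and now $\sh(u_1:\cdots:u_s)=1$. After dividing by a $u_i$ of least valuation and renumbering, we have $u_1=1$ and $v(u_i)\geq0$ for all $i$. Not all $u_i$ lie in $\cG_h$.

Take $D$ large and write $y_i=g_i(Y)$ with $g_i\in\cP$. The polynomial $\sum u_ig_i^\Phi$ vanishes at $P$. By \eqref{eq:J}, its reduction $\sum_{u_i\in\cG_v}u_ig_i$ lies in $\bar\cJ$. By Lemma~\ref{lem:descent}, $\bar\cJ$ is defined by linear equations over $K(\cG_h)$. Representatives of distinct cosets of $\cG_h$ in $\cG$ are linearly independent over this field. Hence $\sum_{u_i\in\cG_h}u_ig_i\in\bar\cJ$.

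By \eqref{eq:small} and \eqref{eq:lower}, the sum $\sum_{u_i\in\cG_h}y_iu_i$ vanishes at a lower scale. It is nonempty and has fewer than $s$ terms, a contradiction.
\end{proof}

\begin{proposition}\label{prop:count}
At every scale, $\cJ_{\hL}=(\cI_{\hL})^\Phi$. In particular, $\dim_\cL\cJ=\dim_K\cI$.
\end{proposition}

\begin{proof}
Since $Y=P\Phi$, \eqref{eq:J} gives $(\cI_{\hL})^\Phi\subseteq\cJ_{\hL}$. As $\Phi$ is invertible, it suffices to prove $\dim\bar\cJ\leq\dim\cI$. By Lemma~\ref{lem:descent}, $\bar\cJ$ is spanned by polynomials $\sum u_ig_i$, with $g_i\in\cP$ and $u_i\in\cG_h$ distinct modulo $\OS$. By \eqref{eq:small}, \eqref{eq:lower} and Lemma~\ref{lem:nonzero}, every $g_i(Y)$ is zero. So $\bar\cJ\subseteq\cI_{K(\cG_v)}$.
\end{proof}

\begin{proposition}\label{prop:glue}
The space $(\cI_\C)^Y$ is defined over $K$.
\end{proposition}

\begin{proof}
Let $P(N)$ be the product of the $A_k$ with $n_k\leq N$. Call a subspace of $\cP$ \emph{$(B,N)$-admissible} if it has dimension $\dim\cI$, its elements vanish at $P(N)$, and it has a basis whose coefficients are sums of at most $B$ terms $cu$ with
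$$c\in K,\quad h(c)\leq B,\qquad u\in\OS,\quad h(u)\leq BN.$$

We claim that, for some $B$, a $(B,N)$-admissible space $W_N$ exists for every integer $N\geq B$. Otherwise, choose $N_\iota\geq\iota$ with no $(\iota,N_\iota)$-admissible space. At this scale $\cJ$ has a basis with coefficients in $K[\cG]$. By Proposition~\ref{prop:count}, this basis gives $(B,N_\iota)$-admissible spaces for a fixed $B$ and almost all $\iota$, a contradiction.

Write $P(N+1)=P(N)M_N$, where $M_N$ has at most $\tau$ factors. Consider any scale with integer values. The basis of $W_N$, and the basis of $W_{N+1}$ translated by $M_N$, each define $\dim\cI$ linearly independent elements of $\cJ$. By Proposition~\ref{prop:count} both are bases of $\cJ$. So $W_N=W_{N+1}^{M_N}$ for almost all $\iota$. Since the scale is arbitrary, this equality holds for all large integers $N$.

Consequently $W=W_N^{P(N)}$ is independent of $N$ for large $N$. It is a $K$-subspace of $\cP$. At any scale with integer values, Proposition~\ref{prop:count} gives
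$$W_\Omega=(\cJ_\Omega)^P=(\cI_\Omega)^{P\Phi}=(\cI_\Omega)^Y.$$
Hence $W_\C=(\cI_\C)^Y$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
Let $Z\subseteq\GL_m(\C)$ be the Zariski closure of $Y$ over $K$. By Theorem~\ref{thm:regular}(i), $Z$ is geometrically irreducible and is also the closure over $\Qbar$. Take $D$ so large that $\cI$ defines $Z$. By Proposition~\ref{prop:glue}, $H_0=ZY^{-1}$ is defined over $K$.

The set $\{y:H_0y\subseteq Z\}$ is $K$-closed and contains $Y$, so it contains $Z$. Thus $H_0H_0\subseteq H_0$, and $I\in H_0$. A closed submonoid of $\GL_m$ is a group, so $H_0$ is a connected algebraic group. We get $Z=YH$ with $H=Y^{-1}H_0Y$. The group $H=\{g:Zg=Z\}$ is defined over $K$.

Let $H'$ be an algebraic $K$-subgroup, with associated $\rho$ and $\bfe$. If $H'\supseteq H$, the point $YH'=[\rho(Y)\bfe]$ is $K$-rational. The product $\prod\rho(A_k)$ is lacunary, with the same points $\bfx_k$. By Theorem~\ref{thm:regular}(ii) the sequence $b_k=Y_kH'$ is local, so the product telescopes modulo $H'$. Conversely, if it telescopes modulo $H'$, then $b_1=\lim A_1\cdots A_{k-1}b_k=YH'$. The coset $YH'$ is then defined over $K$, so it contains $Z=YH$.
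\end{proof}

\section{The proofs of Theorem~\ref{thm:generic} and the corollaries}

In the first two proofs, $H$ is the group of Theorem~\ref{thm:main}, with associated $\rho$ and $\bfe$. By \eqref{eq:head} and \eqref{eq:rational}, for every cut and every $\Gamma$ as in Lemma~\ref{lem:cut} we have
\begin{equation}\label{eq:b}
b:=[\rho(\Phi)\bfe]=\rho(P)^{-1}[\rho(Y)\bfe]\in\bP^d(K(\Gamma)),\qquad\sh(b)\leq C_1.
\end{equation}
Here and below, $C_1,C_2,\ldots$ do not depend on the scale.

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Choose $K$ and $S$ so that the product is of unit type. The group $G$ is defined over $K$ and contains $Y$, so $H\subseteq G$. Assume that (ii) fails. For each $\iota$, pick $j_\iota>\iota$ at which there is no relation with bound $\iota$. Take the scale $N=n_j$, the cut $j$, and $\cL=K(\cG)$. Put $\xi_i=\alpha^{n_{j+i}}\in\cG$ for those $i\in\Z$ with $\nu_i<\infty$.

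By the choice of $j$, the class of $\xi_0$ in $(\cG/\OS)\otimes\Q$ is not in the span of the other $\xi_i$. So there is a homomorphism $\chi:\cG/\OS\to\Q$ with $\chi(\xi_0)=1$ and $\chi(\xi_i)=0$ for $i\neq0$. Define a $K$-derivation $\partial$ of $\cL$ by $\partial u=\chi(u)u$ for $u\in\cG$. Lemma~\ref{lem:gauss} gives $v(\partial y)\geq v(y)$. The field of constants $\cL^\partial$ is therefore closed in $\cL$.

The point $b'=A(\xi_0)^{-1}b$ is defined over $\cL$. By the proof of Lemma~\ref{lem:cut}, it is in the closure of the set of points $A(\xi_1)\cdots A(\xi_i)[\bfe]$, $i\geq0$. Hence it is defined over $\cL^\partial$.

We claim that $b$ is also defined over $\cL^\partial$. For a projective point over $\cL$ with coordinate vector $\bfy$, put $\delta=v(\bfy\wedge\partial\bfy)-2v(\bfy)$. This does not depend on the choice of $\bfy$. If a coordinate of least valuation equals $1$, then $\delta=\min_lv(\partial y_l)$. We have $\delta(b)>0$, because $b$ has a coordinate vector congruent to $\bfe$.

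Write $P=P_\epsilon M_\epsilon$ as in Lemma~\ref{lem:descent}, and put $b_\epsilon=M_\epsilon b$. The matrix $M_\epsilon\equiv I$ is defined over $\cL^\partial$, so $\delta(b_\epsilon)=\delta(b)$. On the other hand, $b_\epsilon=P_\epsilon^{-1}[\rho(Y)\bfe]$ satisfies $\sh(b_\epsilon)\leq C_2\epsilon$. By Proposition~\ref{prop:gcd}, each affine coordinate of $b_\epsilon$ has the form $y=Q_1/Q_0$, where all monomials $u$ of $Q_0$ and $Q_1$ satisfy $|v(u)|\leq2C_2\epsilon/\kappa$. By Lemma~\ref{lem:gauss},
$$\partial y=(Q_0\partial Q_1-Q_1\partial Q_0)/Q_0^2$$
is zero or has valuation at most $8C_2\epsilon/\kappa$. Letting $\epsilon\to0$, we conclude that $\delta(b)=\infty$. This proves the claim.

Since $\partial\xi_0\neq0$, the element $\xi_0$ is transcendental over $\cL^\partial$. The equation $A(\xi_0)b'=b$ thus gives $A(z)b'=b$ identically in $z$, and $z=0$ gives $b'=b$. So the stabilizer $\Phi H\Phi^{-1}$ of $b$ contains $G$. Therefore $\dim H=\dim G$.
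\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:purity}]
By Example~\ref{ex:merge} and induction we may take $s=2$. Let $H$, $H_1$, $H_2$ be the groups of $Y=(Y^{(1)},Y^{(2)})$, $Y^{(1)}$, $Y^{(2)}$. It suffices to show that the point $y=(Y^{(1)},I)H$ is $K$-rational. Indeed, this coset then contains $(Y^{(1)}H_1,I)$, so $H\supseteq H_1\times\{I\}$. By symmetry $H\supseteq H_1\times H_2$.

Fix a scale. Let $\Gamma_i$ be generated by $\OS$ and the elements of $\cG$ represented by sequences in $\Lambda_i$, and put $\cL_i=K(\Gamma_i)$. Since $\Lambda_1\cap\Lambda_2$ is finite, $\Gamma_1\cap\Gamma_2=\OS$.

The fields $\hL_1$ and $\hL_2$ are linearly disjoint over $K$. To see this, let $(\psi_i)$ be an orthogonal family in $\hL_2$ and let $\phi_i\in\hL_1$. We claim that $v(\sum\phi_i\psi_i)=\min v(\phi_i\psi_i)$. Approximating and clearing denominators, we may assume $\psi_i\in K[\Gamma_2]$ and $\phi_i=\sum_uc_{iu}u$, with $u\in\Gamma_1$ distinct modulo $\OS$. The elements $u\sum_ic_{iu}\psi_i$ have no monomials in common, so the claim follows from Lemma~\ref{lem:gauss}.

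Take $\bfe=(1,0,\ldots,0)$ and write $\rho(X)\bfe=(g_0(X),\ldots,g_d(X))$. Fix $l$. By \eqref{eq:b} and Proposition~\ref{prop:gcd} with $\Gamma=\Gamma_1\Gamma_2$, there is a nontrivial relation
\begin{equation}\label{eq:pure}
Q_0\,g_l(\Phi)=Q_1\,g_0(\Phi)
\end{equation}
in which the monomials of $Q_0,Q_1\in K[\Gamma]$ form a point with $\sh\leq2C_1$. Write $Q_i=\sum_uQ_{i,u}u$, with $Q_{i,u}\in K[\Gamma_1]$ and $u\in\Gamma_2$ distinct modulo $\OS$. Among the $u$ that occur, let $u^*$ have least valuation. By Lemma~\ref{lem:gauss} there is a $K$-linear form $\pi$ on $\hL_2$ with $\pi(u^*)=1$ that kills the other $u$ and all elements of valuation greater than $v(u^*)$.

As $\Phi^{(2)}\equiv I$, each $g_l(\Phi)-g_l(\Phi^{(1)},I)$ is a sum of products $\phi\psi$ with $\phi\in\hL_1$, $\psi\in\hL_2$ and $v(\psi)>0$. Applying $1\otimes\pi$ to \eqref{eq:pure} therefore gives
$$Q_{0,u^*}\,g_l(\Phi^{(1)},I)=Q_{1,u^*}\,g_0(\Phi^{(1)},I).$$
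Since $g_0(\Phi^{(1)},I)\equiv1$, we have $Q_{0,u^*}\neq0$. So $(g_l/g_0)(\Phi^{(1)},I)$ is an element of $\cF$ with $\sh\leq2C_1$. Multiplying by $(P^{(1)},I)$, we find that $y$ coincides in $\bP^d(\Omega)$ with a point over $\cF$ having $\sh\leq C_3$.

This holds at every scale. Let $\eta$ be an affine coordinate of $y$ and let $T>0$. Then for all large integers $N$ there is $\eta_N\in K$ with $h(\eta_N)\leq(C_3+1)N$ and $|\eta-\eta_N|\leq e^{-TN}$. If $T$ is large, Liouville's inequality forces $\eta_{N+1}=\eta_N$ for all large $N$. Thus $\eta\in K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}(a)]
Take $A(z)=\left(\begin{smallmatrix}1&z\\1&0\end{smallmatrix}\right)$, $E=A(0)$ and $\bfe=(1,0)$, with $K$ and $S$ such that $\alpha\in\OS$. The continued fraction converges in $\bP^1(\C)$ to $[Y\bfe]$. Suppose that this point is algebraic. By Theorem~\ref{thm:regular}, the tails $t_k=[Y_k\bfe]$ lie in $K^*$ for large $k$, and $t_k=1+\alpha^{n_k}/t_{k+1}\neq1$. We have $t_k-1=O(|\alpha|^{n_k})$ and $h(t_k)=O(n_{k-1})$. By Liouville's inequality, $n_k/n_{k-1}$ is bounded.

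Take $j=\iota$ and $N=n_j$, and let $\Gamma$ be generated by the $\xi_i=\alpha^{n_{j+i}}$, $i\geq0$. By \eqref{eq:rational}, $t_j=q_0/q_1$ with $q_0,q_1\in K[\Gamma]$, and we may arrange $v(q_0)=0$. Define $q_{i+2}=(q_i-q_{i+1})/\xi_i\in K[\Gamma]$. Then $q_i/q_{i+1}=t_{j+i}\equiv1$, so $v(q_i)=0$ for all $i$.

Choose $w\in S$ with $|\alpha|_w>1$. On $\Gamma$, the function $\lambda_w$ is a multiple of $v$. Lemma~\ref{lem:gauss} therefore gives $\lambda_w(q_i)\geq0$. But
$$\lambda_w(q_{i+2})\leq\max\big(\lambda_w(q_i),\lambda_w(q_{i+1})\big)-\log|\alpha|_w,$$
so $\lambda_w(q_i)\to-\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}(b)]
Let $\varphi=(1+\sqrt5)/2$, $\cN=\{n_k:k\geq1\}$ and $\sigma=\sum_{n\in\cN}1/F_n$. We have $1/F_n=\sqrt5\,\varphi^{-n}/(1-(-1)^n\varphi^{-2n})$. Theorem~\ref{thm:regular}(i), for unipotent $2\times2$ matrices, shows that $\sigma$ is transcendental or lies in $\Q(\sqrt5)$. Assume the latter. We compare tails of the expansion of $\sigma$ at suitably chosen places, an approach going back to Erd\H{o}s \cite{Er}.

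Write $\sigma/\sqrt5=\sum_{q\geq1}f(q)\varphi^{-q}$. Here $f(q)$ is the sum of $(-1)^{n(l-1)/2}$ over the factorizations $q=nl$ with $n\in\cN$ and $l$ odd. There is an integer $b\geq1$ such that
$$T(q):=\sum_{t\geq1}f(q+t)\varphi^{-t}=\frac{\varphi^q\sigma}{\sqrt5}-\sum_{0\leq t<q}f(q-t)\varphi^t$$
lies in $b^{-1}\Z[\varphi]$ for all $q$. Its conjugate is $-\sum_{0\leq t<q}f(q-t)(-\varphi)^{-t}+O(\varphi^{-q})$.

Put $M=4\prod_{n\in\cN,\,n\leq L}n$. We claim that if $L$ is large, then for all $d,d'\geq1$,
\begin{equation}\label{eq:jump}
d\equiv d'\pmod M\quad\Longrightarrow\quad|f(d)-f(d')|\neq1.
\end{equation}
Set
$$\eta(q)=\sum_{t>-q,\ t\neq0}\varphi^{-|t|}\,\#\{n\in\cN:\ n>L,\ n\mid q+t\}.$$
For $t\neq0$, the condition $n\mid dp+t$ confines $p$ to at most one residue class, to a modulus at least $n/|t|$. By the Brun--Titchmarsh inequality, and trivially for moduli above $\sqrt x$, it holds for $O(1+\sqrt{|t|/n}\;x/\log x)$ primes $p\leq x$. Only $O(\log(dx+|t|))$ elements $n\in\cN$ can contribute. So, as $x\to\infty$, the mean of $\eta(dp)$ over the primes $p\leq x$ with $p\equiv1\pmod4$ is
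$$O\Big(\sum_{n\in\cN,\,n>L}n^{-1/2}\Big)+o(1),$$
with an absolute implied constant. All but $O_d(\log x)$ of these primes satisfy $f(dp)=f(d)$.

The contribution of the $n\leq L$ to $f$ has period $M$. Hence, if $L$ is large in terms of $b$ and $\cN$, and $d\equiv d'\pmod M$, there is a prime $p$ for which $\Delta=T(dp)-T(d'p)$ and its conjugate $\Delta'$ satisfy
$$|\Delta|\leq\frac1{3b^2},\qquad|\Delta'+f(d)-f(d')|\leq\frac1{3b^2}.$$
If $|f(d)-f(d')|=1$, the norm of $b\Delta$ is a nonzero integer of absolute value less than $1$. This proves \eqref{eq:jump}.

In the next two steps $p$ is an odd prime in a prescribed reduced residue class. Since $\cN$ is lacunary, we can choose $p$ so that no element of $\cN$ dividing the number $d'$ below is a multiple of $p$.

First, the odd part of every $n\in\cN$ divides $M$. Otherwise let $d=2^an'$, with $n'$ odd, be the least exception, and put $g=\gcd(n',M)$. Take $p\equiv n'/g\pmod{M/g}$ and $d'=2^agp$. Then $gp\equiv n'\pmod M$. The terms of $f(d)$ and $f(d')$ agree, except for the term $n=d$ of $f(d)$. This contradicts \eqref{eq:jump}.

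Second, write $M=2^{a_0}M'$ with $M'$ odd. For $a\geq a_0$ and $g\mid M'$, we have $2^ag\in\cN$ if and only if $2^{a+1}g\in\cN$. Otherwise fix $a$ and take the least exception $g$. Put $d=2^ag$ and $d'=2^{a+1}gp$ with $2p\equiv1\pmod{M'}$. Then $f(d)$ counts the $g'\mid g$ with $2^ag'\in\cN$, and $f(d')$ counts those with $2^{a+1}g'\in\cN$. These counts differ by $1$, again contradicting \eqref{eq:jump}.

Thus $2n\in\cN$ for all large $n\in\cN$. Conversely, suppose that this condition holds. By lacunarity, $\cN$ differs by a finite set from a disjoint union of finitely many chains $\{2n,4n,8n,\ldots\}$ with $n$ even; let $r\geq1$ be their number. For even $n$ we have $1/F_n=\sqrt5/(\varphi^n-1)-\sqrt5/(\varphi^{2n}-1)$, so
$$\sum_{i\geq1}\frac1{F_{2^in}}=\frac{\sqrt5}{\varphi^{2n}-1}=\frac{F_{n-1}+F_{n+1}}{2F_n}-\frac{\sqrt5}2.$$
Hence $\sigma+r\sqrt5/2\in\Q$, and $\sigma$ is a quadratic irrational.
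\end{proof}

\end{document}
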